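\documentclass[10pt,a4paper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\C}{\mathbb C}
\newcommand{\im}{\mathrm i}\newcommand{\f}{\varphi}\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
\newcommand{\bv}{\mathbf v}\newcommand{\bu}{\mathbf u}\newcommand{\bK}{\mathbf K}
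\newcommand{\sa}{\mathsf a}\newcommand{\av}[1]{\langle #1\rangle}

\title{Strong nonlinear instability of two dimensional KAM tori\\ for the cubic NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that almost every linearly stable KAM torus constructed by Procesi and Procesi for the cubic Schr\"odinger equation on $\T^2$ is strongly unstable in $H^s$, for every $s>0$, $s\neq1$: arbitrarily close to any of its points there are smooth data whose solutions reach an arbitrarily large $H^s$ norm. This follows from a criterion for a single reducible torus, which requires neither smallness nor integrability. The main step is to add to the torus finitely many small modes, whose actions tune the Floquet exponents of much higher modes into resonance.
\end{abstract}

\section{Introduction and main results}

We study the defocusing cubic Schr\"odinger equation
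\begin{equation}\label{NLS}
\im\partial_tv=-\Delta v+|v|^2v,\qquad x\in\T^2=(\R/2\pi\Z)^2 .
\end{equation}
Smooth solutions are global \cite{Bo93}, and mass and energy bound their $L^2$ and $H^1$ norms. The other Sobolev norms can behave in two very different ways. They remain bounded on the quasi-periodic tori of \cite{GXY,PP,Wa}, and they grow by an arbitrarily large factor along the orbits of \cite{CKSTT,GK}. We show that the second behaviour occurs arbitrarily close to the first. The following notion is due to Hani \cite{Ha}.

\begin{definition}[Strong instability]
An invariant set $\cT$ of smooth functions is \emph{strongly unstable in $H^s$} if for all $q\in\cT$ and $\delta,K>0$ there are a smooth solution $v$ of \eqref{NLS} and a time $T>0$ with
\begin{equation}\label{growth}
\|v(0)-q\|_{H^s}<\delta,\qquad \|v(T)\|_{H^s}>K .
\end{equation}
\end{definition}

The origin is strongly unstable for $s>1$ \cite{CKSTT}. The proof uses the exact resonances between the frequencies $|j|^2$, which correspond to rectangles in $\Z^2$.

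At any other invariant set these resonances are perturbed. At a site of size $N$ the linearized frequency is typically shifted by an amount of order $N^{-2}$. Modes of unit $H^s$ norm interact with each other at the rate $N^{-2s}$, so the shift is negligible only if $s<1$. In this range, strong instability was proved for plane waves in \cite{Ha}, and for a family of finite gap tori by Guardia, Hani, Haus, Maspero and Procesi \cite{GHHMP}. The corresponding long time stability results are in \cite{FGL,MP}.

Recently Chen \cite{Ch} constructed, for every $s>1$, small data whose $H^s$ norm tends to infinity; for $s\ge2$ he finds such data near every plane wave. A smooth solution with diverging norms is announced in \cite{Note}. The backgrounds in \cite{Ha,GHHMP,Ch} depend on one space variable, and the analysis in \cite{GHHMP,Ch} rests on the integrability of the one dimensional equation.

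\paragraph{The problem of KAM tori.}
The tori of \cite{GXY,PP} depend on both space variables, and no integrable structure is available near them. The question of their stability or instability was raised by Haus, Langella, Maspero and Procesi \cite{HLMP}. They identified the asymptotics of the normal frequencies and the higher order Melnikov conditions as the main obstacles, and overcame them for a simplified forced equation, for which they proved long time stability of the origin. We settle the instability question for the equation \eqref{NLS} itself.

\paragraph{The results.}
Let $S=\{k^{(1)},\dots,k^{(d)}\}\subset\Z^2$, $d\ge3$, be generic in the sense of \cite{PP}. We include in this requirement that no two segments joining points of $S$ are parallel or orthogonal. For small $\sa>0$, \cite{PP} provides a set $\cO_\sa\subset\R^d_+$ of positive measure, made of actions $\xi$ of size $\sa$, and linearly stable invariant tori $\cT_\xi$, $\xi\in\cO_\sa$, close to $\{\sum_i\sqrt{\xi_i}\,e^{\im(\f_i+k^{(i)}\cdot x)}\}$. The precise statement is recalled in Theorem \ref{thm:PP}.

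\begin{theorem}\label{thm:main}
Let $\sa$ be small enough. For almost every $\xi\in\cO_\sa$, the torus $\cT_\xi$ is strongly unstable in $H^s$ for every $s\in(0,\infty)\setminus\{1\}$.
\end{theorem}

The conservation laws exclude $s=0$ and $s=1$. To our knowledge, no result of this kind was available for a KAM torus depending on both variables, for any value of $s$.

We deduce Theorem \ref{thm:main} from a statement about a single torus. Integrals are taken with respect to the normalized measure, and $M(u)=\int|u|^2$. The function $u=e^{2\im Mt}v$ solves
\begin{equation}\label{wick}
\im\partial_tu=-\Delta u+(|u|^2-2M(u))u,
\end{equation}
whose Hamiltonian is $H=\int|\nabla u|^2+H_4$, with $H_4=\frac12\int|u|^4-M^2$. Our tori are gauge invariant, so we may work with \eqref{wick}. The phase space is the Wiener algebra $\cA=\{u:\hat u\in\ell^1(\Z^2)\}$, with symplectic form $\varsigma(u,u')=2\,\mathrm{Im}\int\bar uu'$.

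Given any $S=\{k^{(1)},\dots,k^{(d)}\}\subset\Z^2$, put $S^c=\Z^2\setminus S$ and
\[
\bK x=(k^{(i)}\cdot x)_{i\le d},\qquad \pi(\ell)=\sum_i\ell_ik^{(i)},\qquad\eta(\ell)=\sum_i\ell_i\qquad(\ell\in\Z^d).
\]
A function on $\T^d$ has \emph{charge} $e$ if its spectrum lies in $\{\eta=e\}$. We write $\av{\cdot}$ for its mean. Our assumptions are the following.

\begin{itemize}
\item[(H1)] \emph{Reducibility and ellipticity.} There are $Q\not\equiv0$ and $E_1,\dots,E_d$ of charge $1$, $U_j$ of charge $0$ and $V_j$ of charge $-2$ ($j\in S^c$), all analytic and uniformly bounded on one complex strip around $\T^d$, with $\liminf_{|j|\to\infty}|\av{U_j}|>0$. There are $\omega\in\R^d$ and real numbers $\Omega_j=|j|^2+\sigma_j$ with $\sup_j|\sigma_j|<\infty$. Setting $q(\f)=Q(\f+\bK x)$, the function $q(\f-\omega t)$ solves \eqref{wick}. The map
\[
\cG(\f)(\vartheta,y,z)=\vartheta\cdot\partial_\f Q+y\cdot E+\sum_{j\in S^c}\big(z_jU_je^{\im j\cdot x}+\bar z_j\bar V_je^{-\im j\cdot x}\big),
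\]
with all functions evaluated at $\f+\bK x$, is a symplectic isomorphism of $\R^d\times\R^d\times\ell^1(S^c)$ onto $\cA$. In this frame, the solutions with $y=0$ of the equation linearized along $q(\f-\omega t)$ satisfy $\im\dot z_j=\Omega_jz_j$.

\item[(H2)] \emph{Non-resonance.} There are $c,\tau>0$ such that, for $\ell\neq0$ and $p,p'\in S^c$:
\begin{itemize}
\item[(i)] $\mathrm{dist}(\omega\cdot\ell,\Z)\ge c|\ell|^{-\tau}$;
\item[(ii)] $|\omega\cdot\ell-\Omega_p|\ge c|\ell|^{-\tau}$ if $\eta(\ell)=1$, $\pi(\ell)=p$, and
$|\omega\cdot\ell-\Omega_p-\Omega_{p'}|\ge c|\ell|^{-\tau}$ if $\eta(\ell)=2$, $\pi(\ell)=p+p'$;
\item[(iii)] if $\eta(\ell)=1$, $w\in\Z^2$ is primitive, $p=\pi(\ell)+tw$, $p'=\pi(\ell)+t'w^\perp$ and $|t|,|t'|\ge c^{-1}(|\ell|+|w|)^\tau$, then
\[
\big|\omega\cdot\ell-|\pi(\ell)|^2-\sigma_p-\sigma_{p'}\big|\ge c(|\ell|+|w|)^{-\tau}.
\]
\end{itemize}
\end{itemize}
Condition (ii) is part of the usual first and second Melnikov conditions. Condition (iii) is a limiting case of the third one: with $j=p+p'-\pi(\ell)$, the quantity it bounds is $\omega\cdot\ell+|j|^2-\Omega_p-\Omega_{p'}$. No condition of higher order is assumed.

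\begin{theorem}\label{thm:crit}
Assume {\rm(H1)} and {\rm(H2)}. Then $\cT=q(\T^d)$ is strongly unstable in $H^s$ for every $s\in(0,\infty)\setminus\{1\}$. The solution in \eqref{growth} can be chosen so that $\mathrm{dist}_\cA(v(t),\cT)<\delta$ for all $t\in[0,T]$.
\end{theorem}

\begin{remark}
The growth is arbitrarily large but finite. We do not construct an unbounded orbit near $\cT$ or an orbit joining two tori, and we do not bound $T$ in terms of $\delta$ and $K$.
\end{remark}

The proof has three ingredients.

\emph{1. A resonant model.} The transfer takes place on a finite set $\Lambda$ of sites of size at most $CN$, organized as a binary tree of rectangles with a common vertex. We take this geometry from \cite{Ch}. There the common vertex is a harmonic of the background, which (H2)(i) rules out. Here it is one more small mode.

\emph{2. Tuning.} On a quasi-periodic background $b$, the frequency at a high site $j$ is shifted by approximately
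\[
\sum_{k}\frac{|W_k|^2|k|^2}{4(j\cdot k)^2}-\frac{\int|b|^4}{2|j|^2},\qquad W=2(|b|^2-M(b)),
\]
averaged in time. A small extra mode at a site $\kappa$, with $1\ll|\kappa|\ll N$, creates a new harmonic $k$ of $W$. If exactly one $j\in\Lambda$ is nearly orthogonal to $k$, the action of the extra mode controls the frequency of $j$ alone. With one such mode per rectangle we restore all the resonances. The need to match the shifts rectangle by rectangle also arises in \cite{Ch}, where it is met within the family of finite gap solutions.

\emph{3. Non-resonance by the choice of the sites.} Following the solution for a time $N^{2s}$ requires a normal form of very high order. We obtain the necessary Melnikov conditions by choosing the new sites at random, using the large sieve to count lattice points on conics. One family of divisors is controlled only because the last term in the formula above is nonzero. That term comes from the part $q^2\bar u$ of the linearized equation, which is absent from the model of \cite{HLMP}.

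Theorem \ref{thm:crit} is proved in Sections \ref{sec:set}--\ref{sec:inst}, and Theorem \ref{thm:main} in Section \ref{sec:meas}. Three technical lemmas are proved in the Appendix.

\section{Functional setting}\label{sec:set}

Until the end of Section \ref{sec:inst} we assume (H1) and (H2), and $N\to\infty$ is a parameter. The constants $c,C$ may depend on the torus and on $s,\delta,K$, but not on $N$. We put
\[
L=(\log N)^4 .
\]
A vector $w\in\Z^2$ is \emph{short} if $0<|w|\le L^2$, and
$\beta(p)=\min\{|p\cdot w|:w\text{ short}\}$.
Rotating each $z_j$, we assume $\av{U_j}\ge0$.

\subsection{Coordinates near the torus}
We use variables $(\f,Y,z)\in\T^d\times\R^d\times\ell^1(S^c)$, with Liouville form $Y\cdot d\f+\mathrm{Im}\sum\bar z_j\,dz_j$. Hamilton's equations are $\dot\f=-\partial_YH$, $\dot Y=\partial_\f H$, $\im\dot z=\partial_{\bar z}H$. Gauge transformations and translations act by
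\[
(\f,Y,z_j)\mapsto\big(\f+t(1,\dots,1)+\bK x,\;Y,\;e^{\im(t+j\cdot x)}z_j\big).
\]
The monomial $e^{\im\ell\cdot\f}Y^lz^a\bar z^b$ has \emph{degree} $2|l|+|a|+|b|$ and \emph{frequency} $\omega\cdot\ell+\sum(a_j-b_j)\Omega_j$. It is invariant when its charge $\eta(\ell)+\sum(a_j-b_j)$ and its momentum $\pi(\ell)+\sum(a_j-b_j)j$ vanish. Only invariant monomials will occur.

The next lemma is in the spirit of \cite{BB}.

\begin{lemma}\label{lem:coord}
Near $\T^d\times\{0\}\times\{0\}$ there is an analytic, equivariant, symplectic local diffeomorphism $\Psi$ with values in $\cA$, such that $\Psi(\f,0,0)=q(\f)$, $D\Psi(\f,0,0)=\cG(\f)$ and
\begin{equation}\label{H2P}
H\circ\Psi=\mathrm{const}+H_2+P,\qquad H_2=\omega\cdot Y+\sum_j\Omega_j|z_j|^2 .
\end{equation}
Here $P$ is analytic and contains only monomials of degree at least $3$.
\end{lemma}

\begin{proof}
Let $w=\cG(\f)(0,y,z)$ and $u=q(\f)+w$. Since $\cG(\f)$ is symplectic, up to a closed form
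\begin{equation}\label{J}
\mathrm{Im}\int\bar u\,du=(y+J)\cdot d\f+\mathrm{Im}\sum\bar z_j\,dz_j,\qquad J=\tfrac12\varsigma(w,\partial_\f w).
\end{equation}
The function $J$ is a bounded quadratic form in $(y,z)$. We solve $Y=y+J$ for $y$ and set $\Psi(\f,Y,z)=u$. By (H1), the terms of degree at most $2$ of $H\circ\Psi$ are $\mathrm{const}+H_2$. The only part of $H\circ\Psi$ which is unbounded on $\ell^1$ is $\int|\nabla\cG(0,0,z)|^2$, and it has degree $2$.
\end{proof}

For a homogeneous polynomial $F$, let $[F]$ be the sum over $\ell$ of the supremum of the moduli of its coefficients. Cauchy estimates on $\ell^1$ show that the coefficients of the part $P_k$ of degree $k$ of $P$ are $O(e^{-c|\ell|})$, so $[P_k]\le C$ for each fixed $k$. In an invariant monomial, one index is determined by $\ell$ and the other indices. Hence $[F]$ bounds the vector field of $F$ on $\ell^1$. For the same reason, for polynomials of bounded degree with $|\ell|\le L$,
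\begin{equation}\label{bracket}
[\{F,F'\}]\le CL\,[F]\,[F'] .
\end{equation}
Momentum conservation also gives the usual tame bounds in weighted $\ell^1$ spaces. So all flows below preserve smoothness as long as they exist in $\ell^1$, which justifies the computations involving $H_2$.

Finally, the mass generates the gauge transformations. Thus for any equivariant symplectic map $\Theta$ into $\cA$,
\begin{equation}\label{mass}
M\circ\Theta=\mathrm{const}+\sum Y_i+\sum|z_j|^2 .
\end{equation}

\subsection{Asymptotics of Floquet exponents}
Let $\pi:\Z^D\to\Z^2$ and $\varpi:\Z^D\to\R$ be additive maps. On functions on $\T^D$, let $\nabla$ and $\partial_t$ be the Fourier multipliers $\im\pi(\nu)$ and $-\im\varpi(\nu)$, and let $\|\cdot\|$ be the $\ell^1$ norm of the Fourier coefficients. Given $b$, let $W$ be $2|b|^2$ with all harmonics with $\pi(\nu)=0$ removed. Consider the system
\begin{equation}\label{floquet}
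\begin{aligned}
(\sigma+\im\partial_t+2\im j\cdot\nabla+\Delta)U&=WU+b^2V,\\
(-2|j|^2-\sigma-\im\partial_t+2\im j\cdot\nabla+\Delta)V&=WV+\bar b^2U .
\end{aligned}
\end{equation}
It is obtained by inserting $Ue^{\im(j\cdot x-\Omega t)}+\bar Ve^{-\im(j\cdot x-\Omega t)}$, with $\Omega=|j|^2+\sigma$, into the linearization of \eqref{wick} at $b$, when the mass is not varied.

For $D=d$ and $\varpi(\ell)=\omega\cdot\ell$, the quadruple $(b,U,V,\sigma)=(Q,U_j,V_j,\sigma_j)$ solves \eqref{floquet} up to $O(e^{-c|j|})$. This follows from \eqref{H2P} and \eqref{mass}: the only error comes from the monomials $e^{\im\ell\cdot\f}Y_iz_j$ of $P$, for which $|\ell|\ge c|j|$.

\begin{lemma}\label{lem:eik}
Let $\cH'\subset\Z^D$ be a finite symmetric set containing $0$, and let $\cH$ be the set of sums of four of its elements. Let $b,U,V$ have spectrum in $\cH'$ and solve \eqref{floquet} up to errors of norm at most $B^{-4}$, with $\|b\|+\|U\|+\|V\|+|\sigma|+|\av U|^{-1}\le C$. Assume that $B$ is large, that $1\le\varrho^4\le B\le|j|$, and that for $\nu\in\cH\setminus\{0\}$
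\[
|\pi(\nu)|^2+|\varpi(\nu)|\le\varrho,\qquad
|j\cdot\pi(\nu)|\ge B\ \text{ if }\pi(\nu)\ne0,\qquad
|\varpi(\nu)|\ge\varrho^{-1}\ \text{ if }\pi(\nu)=0 .
\]
Then $\|U-\av U\|\le C\varrho^2/B$, $\|V\|\le C|j|^{-2}$ and
\begin{equation}\label{shift}
\sigma=\sum_{\pi(\nu)\neq0}\frac{|W_\nu|^2|\pi(\nu)|^2}{4(j\cdot\pi(\nu))^2}-\frac{\av{|b|^4}}{2|j|^2}+O(\varrho^3B^{-3}).
\end{equation}
\end{lemma}

The proof is in the Appendix. We apply the lemma to $Q,U_p,V_p$ truncated to $|\ell|\le L$, with $\varrho=L^C$, using (H2)(i). The main term of \eqref{shift} is then
\begin{equation}\label{F}
F(p)=\sum_w\frac{c_w}{(p\cdot w)^2}-\frac{c_0}{|p|^2},\qquad c_w\ge0,\quad\sum_wc_w\le C,\quad c\le c_0\le C,
\end{equation}
where $w$ runs over the short primitive vectors up to sign. Since $\cG$ is symplectic, $\av{|U_p|^2}-\av{|V_p|^2}=1$. We obtain the following.

\begin{corollary}\label{cor:asy}
Fix $c>0$. If $|p|\le N^2$ and $\beta(p)\ge N^c$, then
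\[
\sigma_p=F(p)+O(L^C\beta(p)^{-3})=O(\beta(p)^{-2}).
\]
Moreover $U_p-1$ and $V_p$, with any fixed number of their derivatives, are $O(L^C/\beta(p))$.
\end{corollary}

\section{The resonant model}

Let $\cV$ consist of the binary words $\alpha$ of length $|\alpha|\le G$ and of one more symbol $*$. The words of length $G$ are the \emph{leaves}. We identify $\R^2$ with $\C$. A \emph{tree} is a family $(\lambda_v)_{v\in\cV}$ with
\[
\lambda_*=0,\qquad\lambda_{\alpha0}=\lambda_\alpha\frac{1+o_\alpha}2,\qquad\lambda_{\alpha1}=\lambda_\alpha\frac{1-o_\alpha}2,\qquad|o_\alpha|=1\quad(|\alpha|<G).
\]
Thus $\lambda_*,\lambda_{\alpha0},\lambda_\alpha,\lambda_{\alpha1}$ form a rectangle. Let $\cL\subset\Z^\cV$ be generated by the vectors $e_{\alpha0}+e_{\alpha1}-e_\alpha-e_*$. For $g\in\cL$ and any tree, the sums $\sum g_v$, $\sum g_v\lambda_v$ and $\sum g_v|\lambda_v|^2$ vanish. For a generic tree there are no other resonances, of any order.

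\begin{lemma}\label{lem:tree}
For every $G$ there is a tree $\lambda^0$ with root $\lambda^0_\emptyset=1+\im\sqrt2$ and $|\lambda^0_{\alpha i}|^2\le\frac23|\lambda^0_\alpha|^2$, such that for all $g\in\Z^\cV$:
\begin{itemize}
\item[(a)] if $\sum g_v=0$ and $\sum g_v\lambda^0_v=0$, then $g\in\cL$;
\item[(b)] if $\sum g_v=1$ and $|\sum g_v\lambda^0_v|^2=\sum g_v|\lambda^0_v|^2$, then $g\in e_v+\cL$ for some $v$.
\end{itemize}
Moreover, the only nonzero elements of $\cL$ of the form $e_{v_1}+e_{v_2}-e_{v_3}-e_{v_4}$ are the generators and their opposites.
\end{lemma}

The proof is in the Appendix. On $\C^\cV$ consider the seminorm $|a|_s^2=\sum|\lambda_v^0|^{2s}|a_v|^2$ and the Hamiltonian
\begin{equation}\label{toy}
h_\Gamma=\Gamma|a_*|^2-\frac12\sum_{v}|a_v|^4+4\,\mathrm{Re}\sum_{|\alpha|<G}a_{\alpha0}a_{\alpha1}\bar a_\alpha\bar a_* .
\end{equation}

\begin{lemma}\label{lem:toy}
Given $s>0$, $s\ne1$, and $\delta,K>0$, there are $G$, $\Gamma>0$, $T_0>0$ and a solution of $\im\dot a=\partial_{\bar a}h_\Gamma$ with $|a(0)|_s<\delta$ and $|a(T_0)|_s>K$.
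\end{lemma}

\begin{proof}
By the scaling $a(t)\mapsto\lambda a(\lambda^2t)$, $\Gamma\mapsto\lambda^2\Gamma$, it is enough to make $|a(T_0)|_s/|a(0)|_s$ large.

Put $a_*=-\im\sqrt\Gamma\,b$ with $b(0)=1$, and use the time $t'=2\sqrt\Gamma\,t$. As long as the $a_\alpha$ are bounded, conservation of $\sum|a_v|^2$ gives $\Gamma-|a_*|^2=O(1)$, hence $db/dt'=O(\Gamma^{-1/2})$. So, as $\Gamma\to\infty$, the $a_\alpha$ converge on bounded intervals to the solution of
\[
\frac{da_\alpha}{dt'}=a_{\alpha0}a_{\alpha1}-a_{\mathrm{parent}(\alpha)}\,\bar a_{\mathrm{sibling}(\alpha)},
\]
where missing vertices contribute $0$. For real $a_\alpha=X_{|\alpha|}$ this is the dyadic model (compare \cite{KP})
\[
X_k'=X_{k+1}^2-X_{k-1}X_k,\qquad X_{-1}=X_{G+1}=0,
\]
which conserves $\sum X_k^2$.

Start from $X=(0,\dots,0,1)$. All derivatives of $X$ are bounded, and $X_0$ increases to a limit. Hence $X_1^2=X_0'\to0$. If $X_k\to0$, then $X_k'\to0$ and so $X_{k+1}\to0$. Therefore $X\to(1,0,\dots,0)$.

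Along this orbit $|a|_s^2$ goes from $\sum_{|\alpha|=G}|\lambda^0_\alpha|^{2s}$ to $|\lambda^0_\emptyset|^{2s}$. Since $\sum_{|\alpha|=G}|\lambda^0_\alpha|^2=|\lambda^0_\emptyset|^2$, for $s>1$ it grows by a factor at least $(3/2)^{G(s-1)}$. For $s<1$ it decreases by a factor at least $(3/2)^{G(1-s)}$, and we use the reversed solution $-X(t'_0-t')$. We choose first $G$, then the length of the time interval, then $\Gamma$.
\end{proof}

From now on $G,\lambda^0,\Gamma,T_0$ and $a(t)$ are fixed. We call the vertices $\alpha0$ and $*$ \emph{tuned}. There are $n=2^G$ of them, and we list them as $v(1),\dots,v(n)$, with $v(n)=*$. Let $\bu_i$ be a unit vector orthogonal to $\lambda^0_{v(i)}$.

\section{Non-resonance conditions}

We fix the following scales, all of which are powers of $N$ up to constants:
\begin{gather*}
\theta=\frac{\min\{1,s,|1-s|\}}{100n},\qquad\e=N^{-s},\qquad\mu=N^{-\theta/10},\qquad R=\mu^{-1/(s+30)},\\
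R_i=R^{100^{i-n}},\qquad\gamma_i=R_i^{-3}\quad(0\le i\le n),\qquad\gamma=\gamma_n/2,\\
\widehat B=N^{1-\theta},\qquad B=B_1=\dots=B_{n-1}=N^{1-2\theta},\qquad B_n=\min\{B,\mu/\e\}.
\end{gather*}
Note that $B_n\ge\mu^{-500}$, and that
\begin{equation}\label{cases}
s>1:\ \ B_n=B,\ \ \e=o(\mu/B);\qquad\qquad s<1:\ \ B_n=\mu/\e,\ \ \mu/B=o(\e).
\end{equation}
Put $A=4s+20$, and fix an integer $r$, independent of $N$, with $\gamma^r\le N^{-3A}$.

Let $h$ be a uniformly random lattice point in a square of side $\rho\ge N^c$ contained in $\{|h|\le CN\}$. If $f(h)=c_1|h|^2+w\cdot h+c_2$ has integer coefficients and is not constant, then fixing one coordinate of $h$ gives
\begin{equation}\label{prob}
\mathbb P(|f(h)|\le X)\le CX/\rho\qquad(X\ge1).
\end{equation}

We say that $(\pi,p,j,p')$ is a \emph{special rectangle} if $p=\pi+tw$, $p'=\pi+t'w^\perp$ and $j=p+p'-\pi$, with $t,t'\in\Z$ and $w$ short and primitive.

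\begin{lemma}\label{lem:circ}
Let $h$ be as above. Let $\pi\in\Z^2$, $e\in\Z$ and distinct points $\lambda_v\in\Z^2$ have size at most $N^3$, and put $j_v=h+\lambda_v$. Let $g\ne0$ be an integer vector with $|g|=\sum|g_v|\le4r$, which either has a single nonzero entry or satisfies $|g|=2$. With probability at least $1-\rho^{-1/3}$, every solution $p,p'\in\Z^2$ of
\[
p+p'=\pi+\sum g_vj_v,\qquad|p|^2+|p'|^2=e+\sum g_v|j_v|^2
\]
satisfies one of the following:
\begin{itemize}
\item[(a)] $\beta(p),\beta(p')\ge\rho^{1/10}$;
\item[(b)] $g=e_v$, $e=|\pi|^2$, and either $j_v\in\{p,p'\}$ or $(\pi,p,j_v,p')$ is a special rectangle.
\end{itemize}
\end{lemma}

The proof is in the Appendix.

\subsection{The tuning sites}
We choose sites $\kappa_1,\dots,\kappa_n$ one after the other. Let $\cH_i$ be the set of $\nu=\ell+\sum_{a\le i}\nu_ae_a\in\Z^d\oplus\Z^n$ with $|\ell|\le4L$ and $\sum|\nu_a|\le4r$. It has at most $L^C$ elements. Put
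\[
\pi(\nu)=\pi(\ell)+\sum\nu_a\kappa_a,\qquad\eta(\nu)=\eta(\ell)+\sum\nu_a,\qquad\omega(\nu)=\omega\cdot\ell+\sum\nu_a\Omega_{\kappa_a}.
\]
Let $\mathcal W_i$ consist of the short vectors and the nonzero elements of $\pi(\cH_i)$. Let $F_w$ be the function \eqref{F} with the terms of $w$ and $w^\perp$ removed.

\begin{lemma}\label{lem:kappa}
There are $\kappa_i=R_i\bu_i+O(R_i/L)\in\Z^2$, $1\le i\le n$, such that:
\begin{itemize}
\item[(K1)] $|\kappa_i\cdot w|,\ |\kappa_i\cdot w^\perp|\ge R_i^{0.99}$ for all $w\in\mathcal W_{i-1}$;
\item[(K2)] $|F(\kappa_i)|,\ |F_w(\kappa_i)|\ge R_i^{-5/2}$ for all short primitive $w$;
\item[(K3)] the conclusion of Lemma \ref{lem:circ} holds for the single point $j=\kappa_i$, with $\rho=R_i/L$, for all $0<|g|\le4r$ and all $\pi=\pi(\nu)$, $|e-\omega(\nu)|\le L$, $\nu\in\cH_{i-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $\kappa_i$ at random in the square of side $R_i/L$ centred at $R_i\bu_i$. By \eqref{prob} and Lemma \ref{lem:circ}, (K1) and (K3) hold with probability $1-o(1)$.

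For (K2), let $\phi$ be the argument of $p$. Each of the functions $|p|^2F(p)$, $|p|^2F_w(p)$ has the form $f(\phi)-c_0$, where $f$ is a nonnegative combination of at most $L^C$ translates of $\sec^2$. Between consecutive poles we have $f''\ge2f\ge0$. So the set $\{|f-c_0|\le R_i^{-2/5}\}$ is a union of at most $L^C$ intervals. On each of them $f''\ge c_0\ge c$, so each has length $O(R_i^{-1/5})$. Hence (K2) fails with probability at most $L^CR_i^{-1/5}$.
\end{proof}

We write $\cK=\{\kappa_1,\dots,\kappa_n\}$. Since $R_i=R_{i-1}^{100}$, if $\nu\in\cH_n$ and $\pi(\nu)=0$ then $\nu\in\Z^d$.

\begin{lemma}\label{lem:meln}
Let $0\le i\le n$ and $\nu\in\cH_i$.
\begin{itemize}
\item[(a)] If $\nu\ne0$, then $\mathrm{dist}(\omega(\nu),\Z)\ge\gamma_i$.
\item[(b)] If $\nu\notin\Z^d$ and $\big||\pi(\nu)|^2-\omega(\nu)\big|\le L$, then $\nu=\ell+e_a$ with $\pi(\ell)=0$.
\item[(c)] Let $\eta(\nu)=1$ and $\big||\pi(\nu)|^2-\omega(\nu)\big|\le L$. If $(\pi(\nu),p,j,p')$ is a special rectangle with $|j|\le CN$ and $\beta(j)\ge R_i^{10}$, then $|\omega(\nu)+\Omega_j-\Omega_p-\Omega_{p'}|\ge\gamma_i$.
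\item[(d)] Let $p,p'\in S^c\setminus\cK$. If $\eta(\nu)=1$ and $\pi(\nu)=p$, then $|\omega(\nu)-\Omega_p|\ge\gamma_i$. If $\eta(\nu)=2$ and $\pi(\nu)=p+p'$, then $|\omega(\nu)-\Omega_p-\Omega_{p'}|\ge\gamma_i$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $i$. For $i=0$, (a) and (d) follow from (H2), (b) is empty, and (c) is covered by the argument below. For $i\ge1$ write $\nu=\nu'+te_i$ with $\nu'\in\cH_{i-1}$. In (a), (b) and (d) we may assume $t\ne0$. By (K1) and Corollary \ref{cor:asy},
\begin{equation}\label{sk}
\sigma_{\kappa_a}=F(\kappa_a)+O(R_a^{-2.9})=O(R_a^{-1}).
\end{equation}

(a) We have $\omega(\nu)\equiv\omega(\nu')+t\sigma_{\kappa_i}$ modulo $\Z$. If $\nu'\ne0$, use the inductive hypothesis and \eqref{sk}. If $\nu'=0$, use \eqref{sk} and (K2).

(b) We have $|\pi(\nu)|^2-\omega(\nu)=t(t-1)|\kappa_i|^2+2t\,\kappa_i\cdot\pi(\nu')+O(R_{i-1}^2)$. This forces $t=1$, and then $\pi(\nu')=0$ by (K1).

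(c) The divisor equals $\omega(\nu)-|\pi(\nu)|^2-\sigma_p-\sigma_{p'}+O(R_i^{-20})$. Write $p=\pi(\nu)+t_1w$ and $p'=\pi(\nu)+t_2w^\perp$. The bound on $\beta(j)$ gives $|t_1|,|t_2|\ge R_i^9$. If $\nu\in\Z^d$ we conclude by (H2)(iii).

Otherwise, by (b), $\nu=\ell+e_a$ and $\pi(\nu)=\kappa_a$. Then $p\cdot w^\perp=\kappa_a\cdot w^\perp$, while $|p\cdot w_1|\ge R_i^8$ for every short $w_1$ not parallel to $w^\perp$. By (K1) and Corollary \ref{cor:asy},
\[
\sigma_p=\frac{c_{w^\perp}}{(\kappa_a\cdot w^\perp)^2}+O(R_a^{-2.9}),\qquad\text{and likewise}\qquad\sigma_{p'}=\frac{c_w}{(\kappa_a\cdot w)^2}+O(R_a^{-2.9}).
\]
So the divisor is $\omega\cdot\ell+F_w(\kappa_a)+O(R_a^{-2.9})$. We conclude by (H2)(i) if $\ell\ne0$, and by (K2) if $\ell=0$.

(d) If the first inequality failed, (b) would give $p\in\cK$. Suppose that the second one fails. Then the integer $e=|p|^2+|p'|^2-t|\kappa_i|^2$ is $\omega(\nu')+O(1)$, so (K3) applies. Alternative (b) of Lemma \ref{lem:circ} is excluded by $p,p'\notin\cK$ and by (c) for $i-1$. In alternative (a), the divisor is $\omega(\nu')-e+o(\gamma_{i-1})$, so $\nu'=0$ and $e=0$. Then $t=2$, $p+p'=2\kappa_i$ and $|p|^2+|p'|^2=2|\kappa_i|^2$. This gives $p=p'=\kappa_i$, a contradiction.
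\end{proof}

Fix $\pi_0\in\Z^2$ with $c_Q:=\sum_{\pi(\ell)=\pi_0}|Q_\ell|^2>0$, and put
\[
\bv_a=\frac{\kappa_a-\pi_0}{|\kappa_a-\pi_0|}=\bu_a+o(1).
\]
We shall use two consequences of (K1):
\begin{gather}
(\kappa_a-\pi_0)\cdot w\ne0\qquad\text{for all }w\in\mathcal W_n,\label{notperp}\\
\kappa_i-\pi(\ell)\parallel\bv_a,\quad|\ell|\le4L\qquad\Longrightarrow\qquad i=a,\quad\pi(\ell)=\pi_0.\label{notpar}
\end{gather}
To check them, look at the largest $\kappa$ which appears in the two vectors. If it appears in only one of them, its contribution to the scalar or exterior product dominates, by (K1). If it appears in both, then in \eqref{notperp} the term $|\kappa_a|^2$ dominates. In \eqref{notpar} the difference of the two vectors is then zero or short, and no short $w$ is parallel to $\bv_a$, by \eqref{notperp} applied to $w^\perp$.

\subsection{The cascade sites}
Put $\rho=B_n/L$, and let $\mathcal Q$ be the square of side $\rho$ centred at $h^0=\widehat B\bv_n^\perp+B_n\bv_n$.

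\begin{lemma}\label{lem:Lambda}
There is a tree $\lambda_v=N\lambda_v^0+o(N)\in\Z^2$ such that, for every $h\in\mathcal Q\cap\Z^2$, the points $j_v=h+\lambda_v$ satisfy:
\begin{itemize}
\item[(a)] $j_{v(a)}\cdot\bv_a=B_a(1+o(1))$ for $1\le a\le n$;
\item[(b)] $|j_v\cdot w|\ge\widehat B/R^2$ for all $v\in\cV$ and $w\in\mathcal W_n$, unless $v=v(a)$ and $w\parallel\bv_a$.
\end{itemize}
In particular $\beta(j_v)\ge\widehat B/R^2$ and $\sigma_{j_v}=O(1/N)$.
\end{lemma}

\begin{proof}
We first build a real tree with root $N\lambda_\emptyset^0$. Suppose that $\lambda_\alpha$ has been chosen and that $\alpha0=v(a)$. After division by $N$, the line $\{x:(h^0+x)\cdot\bv_a=B\}$ converges to the line through $0$ and $\lambda^0_{\alpha0}$. By transversality, it meets the circle with diameter $[0,\lambda_\alpha]$ at a point $\lambda_{\alpha0}=N\lambda^0_{\alpha0}+o(N)$. Put $\lambda_{\alpha1}=\lambda_\alpha-\lambda_{\alpha0}$.

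Next, replace each $o_\alpha$ by a rational point of the unit circle within $N^{-3\theta}$ of it, with denominator $O(N^{6\theta})$. The ratios $\lambda_\alpha/\lambda_\emptyset$ then have a common denominator $D\le N^{1/10}$. Move the root to the nearest point of $D\Z^2$. We obtain an integer tree, whose points have moved by $O(N^{1-3\theta})=o(B)$. This proves (a).

For (b), note that $|w|\le CR$. There are three cases.
\begin{itemize}
\item If $v=v(a)$, then $j_v=X\bv_a^\perp+O(B)$ with $|X|\ge\widehat B/2$, and $|\bv_a^\perp\cdot w|\ge1/(2R)$ unless $w\parallel\bv_a$.
\item If $v$ is the sibling of $v(a)$, then $j_v=X\bv_a+O(\widehat B)$ with $|X|\ge cN$, and $|\bv_a\cdot w|\ge1/(2R)$ by \eqref{notperp}.
\item If $v$ is the root, then $j_v=N(1,\sqrt2)+O(\widehat B)$, and $|(1,\sqrt2)\cdot w|\ge c/R$.
\end{itemize}
In each case the error term is negligible, since $R^2N^{-\theta}\to0$.
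\end{proof}

Let $\Lambda=\{j_v:v\in\cV\}$. Let $\cP\supset\Lambda$ be the set of lattice points on the circles with diameter $[j,j']$, $j,j'\in\Lambda$. The variables $z_p,\bar z_p$ with $p\notin\cK\cup\Lambda$ are called \emph{external}.

An invariant monomial of degree at most $r$ with $|\ell|\le L$ is called \emph{resonant} if its frequency is less than $\gamma$ in modulus. Its \emph{net exponents} are the vectors $\nu=\ell+\sum\nu_ae_a\in\cH_n$ and $g\in\Z^\cV$, where $\nu_a$ and $g_v$ are the exponents of $z_{\kappa_a}$ and $z_{j_v}$ minus those of their conjugates.

\begin{proposition}\label{prop:res}
One can choose $h\in\mathcal Q\cap\Z^2$ so that the following hold.
\begin{itemize}
\item[(i)] A resonant monomial without external variables has $\nu=0$ and $g\in\cL$.
\item[(ii)] No resonant monomial has degree one in the external variables.
\item[(iii)] If a resonant monomial has external part $\bar z_p\bar z_{p'}$ and $|g|\le2$, then $\nu=0$, $g=e_v+e_{v'}$ and $p,p'\in\cP$.
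\item[(iv)] For $p\in\cP$ we have $\beta(p)\ge\rho^{1/2}$. An invariant monomial $e^{\im\ell\cdot\f}z_p^\pm z_{p'}^\pm z_k^\pm$, with $p,p'\in\cP$ and $|\ell|\le L$, has frequency at least $\rho^{1/2}/2$ in modulus, unless $z_p^\pm z_{p'}^\pm=|z_p|^2$. Here $z^+=z$, $z^-=\bar z$, and the signs are independent.
\end{itemize}
\end{proposition}

\begin{proof}
Take $h$ at random. Only finitely many $g$ occur and $\lambda/N\to\lambda^0$. So for large $N$ the conclusions (a) and (b) of Lemma \ref{lem:tree} hold whenever $\lambda/N$ satisfies their hypotheses up to $o(1)$.

(i) The frequency is $\omega(\nu)+O(1/N)$ modulo $\Z$, so $\nu=0$ by Lemma \ref{lem:meln}(a). Invariance and Lemma \ref{lem:tree}(a) give $g\in\cL$.

(ii) By conjugation we may assume that the external variable is $\bar z_p$. Put $t=\sum g_v$ and $\lambda_g=\sum g_v\lambda_v$. Then $p=th+\lambda_g+\pi(\nu)$, and resonance implies that
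\begin{align*}
|p|^2-\sum g_v|j_v|^2={}&t(t-1)|h|^2+2h\cdot\big((t-1)\lambda_g+t\pi(\nu)\big)\\
&+|\lambda_g+\pi(\nu)|^2-\sum g_v|\lambda_v|^2
\end{align*}
is $O(R^2)$. By \eqref{prob}, with probability $1-o(1)$ this happens only for those $(\nu,g)$ for which the right hand side is constant in $h$. There are two such cases. If $t=1$ and $\pi(\nu)=0$, Lemma \ref{lem:tree}(b) gives $p\in\Lambda$, which is not external. If $t=0$ and $\lambda_g=0$, then $g\in\cL$ and $p=\pi(\nu)$. The frequency is then $\omega(\nu)-\Omega_p+O(1/N)$, contradicting Lemma \ref{lem:meln}(d).

(iii) The case $g=0$ is excluded by Lemma \ref{lem:meln}(d). With probability $1-o(1)$, the conclusion of Lemma \ref{lem:circ} holds for all $0<|g|\le2$ and all $\pi=\pi(\nu)$, $|e-\omega(\nu)|\le L$, $\nu\in\cH_n$. Its alternative (b) is excluded by Lemma \ref{lem:meln}(c), since $p,p'$ are external. In alternative (a) the frequency is $\omega(\nu)-e+O(\rho^{-1/5})$, so $\nu=0$ and $e=0$. Then $\sum g_v=2$, so $g=e_v+e_{v'}$, and $j_v,p,j_{v'},p'$ form a rectangle.

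(iv) The set $\cP-h$ does not depend on $h$, and has $N^{o(1)}$ elements by the divisor bound. Up to a sign and an error $O(L)$, the frequencies in question are
\[
|p|^2+|p'|^2\pm|p+p'\pm\pi(\ell)|^2\qquad\text{or}\qquad|p|^2-|p'|^2\pm|p-p'\pm\pi(\ell)|^2\quad(p\ne p').
\]
These, as well as $p\cdot w$, are nonconstant polynomials in $h$. Apply \eqref{prob} with $X=\rho^{1/2}$.
\end{proof}

\section{The normal form}

Let $\cD(\varrho)$ be the complex domain $\{|\mathrm{Im}\,\f|<L^{-1/2},\ |Y|<\varrho^2,\ \|z\|_{\ell^1},\|\bar z\|_{\ell^1}<\varrho\}$, where $z$ and $\bar z$ are independent. The first step is a standard resonant normal form in $\ell^1$ (compare \cite{FG}).

\begin{proposition}\label{prop:NF}
There is a real analytic, equivariant, symplectic map $\Theta=\Psi\circ\Phi$, bounded on $\cD(\gamma^3)$ uniformly in $N$, with
\[
H\circ\Theta=\mathrm{const}+H_2+Z+\cR,\qquad Z=\sum_{k=3}^rZ_k,\qquad[Z_k]\le C(L/\gamma)^{k-3}.
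\]
Here $Z_k$ is a sum of resonant monomials of degree $k$, and the vector field of $\cR$ is $O(N^{-2A})$ on $\cD(\gamma^3)$.
\end{proposition}

\begin{proof}
Truncate $P$ to degree at most $r$ and to $|\ell|\le L^{1/2}$. On $\cD(2\gamma^2)$, with the width of the strip doubled, the discarded part has vector field $O(N^{-3A})$. We set it aside.

For $k=3,\dots,r$, let $F_k$ be the part of degree $k$ of the current Hamiltonian and let $Z_k$ be its resonant part. Solve $\{H_2,\chi_k\}=Z_k-F_k$ by dividing each coefficient by its frequency, and compose with the time one map of the flow $\Phi^t_k$ of $\chi_k$. By \eqref{bracket} and induction,
\[
[F_k]\le C(L/\gamma)^{k-3},\qquad[\chi_k]\le[F_k]/\gamma,
\]
and only harmonics $|\ell|\le kL^{1/2}\le L$ occur.

In the rescaled variables $(L^{1/2}\f,\gamma^{-4}Y,\gamma^{-2}z)$, the vector fields of $F_k$, $Z_k$ and $\chi_k$ are $O(L\gamma)$. So the flows are $C^1$-close to the identity on slightly smaller domains, and their composition $\Phi$ is defined on $\cD(\gamma^2)$. Since $H_2\circ\Phi_k^1-H_2=\int_0^1(Z_k-F_k)\circ\Phi_k^t\,dt$, the vector field of the perturbation of $H_2$ stays bounded. At the end, the part of degree greater than $r$ has a bounded vector field on $\cD(\gamma^2)$. By the Schwarz lemma this vector field is $O(\gamma^{r-1})$ on $\cD(\gamma^3)$. Passing between the original and the rescaled variables costs at most a factor $\gamma^{-4}$.
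\end{proof}

The next lemma says that the torus does not change the quartic interactions on $\cP$.

\begin{lemma}\label{lem:quartic}
For a resonant monomial $z_{p_1}\bar z_{p_2}z_{p_3}\bar z_{p_4}$ with all $p_i\in\cP$, the coefficient in $Z_4$ equals the coefficient in $H_4(\sum z_pe^{\im p\cdot x})$, up to an error $o(1)$ which is uniform in the $p_i$.
\end{lemma}

\begin{proof}
The polynomial $Z_4$ is the resonant part of $P_4+\frac12\{P_3+Z_3,\chi_3\}$, with $P$ truncated as above. Call a quantity negligible if it is $O(L^C\rho^{-1/2})$. By Proposition \ref{prop:res}(iv) and Corollary \ref{cor:asy}, for $p\in\cP$ the column of $\cG$ corresponding to $z_p$ is $z_pe^{\im p\cdot x}$ up to a negligible error, and its $\f$-derivative is negligible.

If $w_1,w_2$ are columns of $\cG$, then $\varsigma(w_1,w_2)$ is constant, so $\varsigma(w_1,\partial_\f w_2)=\varsigma(w_2,\partial_\f w_1)$. Hence every coefficient of the form $J$ in \eqref{J} with an index in $\cP$ is negligible. The same then holds for the Taylor coefficients of $y(\f,Y,z)$. This has two consequences.

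First, the coefficients of $P_4$ with four indices in $\cP$ are those of $H_4$, up to negligible errors.

Second, the coefficient of $|z_p|^2z_k^\pm$ in $P_3$ is negligible for $p\in\cP$ and any $k$. Indeed, up to negligible errors it is a derivative at $q$, in a bounded direction, of $\partial_{\hat u_p}\partial_{\bar{\hat u}_p}H_4=-2|\hat u_p|^2$, and $\hat q_p$ is exponentially small.

Together with Proposition \ref{prop:res}(iv), this shows that all coefficients of $\chi_3$ with two indices in $\cP$ are $O(L^C\rho^{-1/2}/\gamma)$. So the contractions in $(z,\bar z)$ contribute $o(1)$ to the bracket. A contraction in $(\f,Y)$ would require a monomial $e^{\im\ell\cdot\f}Y_iz_p^\pm$ with $p\in\cP$ and $|\ell|\le L$, which is not invariant.
\end{proof}

We now describe $\Theta$ when $Y$ and the external variables vanish. By equivariance,
\[
\Theta(\f,0,z)(x)=\mathfrak u\big(\f+\bK x,(z_je^{\im j\cdot x})_{j\in\cK\cup\Lambda}\big),
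\]
where $\mathfrak u$ is a bounded analytic function of finitely many variables. By Cauchy estimates,
\begin{equation}\label{cauchy}
\big|\text{coefficient of }e^{\im\ell\cdot\f}z^a\bar z^b\text{ in }\mathfrak u\big|\le Ce^{-|\ell|L^{-1/2}}(C\gamma^{-3})^{|a|+|b|}.
\end{equation}
As $\chi_3$ contains no monomial $e^{\im\ell\cdot\f}Y_iz_j^\pm$ with $j\in\cK\cup\Lambda$, the map $\Phi$ is tangent to the identity in these directions. Therefore
\begin{equation}\label{ulin}
\mathfrak u=Q(\f)+\sum_{j\in\cK\cup\Lambda}\big(z_jU_j(\f)+\bar z_j\bar V_j(\f)\big)+O(\gamma^{-6}|z|^2).
\end{equation}

\begin{lemma}\label{lem:Hs}
Let $z$ be supported in $\cK\cup\Lambda$, with $|z_j|\le C\mu$ on $\cK$ and $|z_j|\le C\e$ on $\Lambda$. Then
\[
\Theta(\f,0,z)=q(\f)+\sum_{j\in\Lambda}z_je^{\im j\cdot x}+o(1)\qquad\text{in }H^s\cap\cA .
\]
\end{lemma}

\begin{proof}
We sum the series using \eqref{cauchy}. The terms of positive degree without variables from $\Lambda$ contribute $O(L^CR^s\mu\gamma^{-3})$. The terms of degree at least two with a variable from $\Lambda$ contribute $O(L^CN^s\e\mu\gamma^{-6})$. Both are $o(1)$, since $\mu=R^{-s-30}$ and $\gamma=R^{-3}/2$. The remaining terms are linear, and we use \eqref{ulin} and Corollary \ref{cor:asy}.
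\end{proof}

\paragraph{Tuning the frequencies.}
Put $m_a=|z_{\kappa_a}|^2$. By Proposition \ref{prop:res}(i) and (ii), the subspace where the external variables vanish is invariant for $H_2+Z$, and on it
\begin{equation}\label{restricted}
H_2+Z=H^0(Y,m)+\sum_{v\in\cV}\big(|j_v|^2+\sigma_v(Y,m)\big)|z_{j_v}|^2+Z'(Y,m,z_\Lambda).
\end{equation}
Here $H^0$, $\sigma_v$ and $Z'$ are polynomials. The monomials of $Z'$ have degree at least $4$ in $z_\Lambda$ and net exponent in $\cL$.

\begin{proposition}\label{prop:tune}
There is $m^0\in[c\mu^2,C\mu^2]^n$ such that, at $(Y,m)=(0,m^0)$,
\begin{equation}\label{tuned}
\sigma_{\alpha0}+\sigma_{\alpha1}-\sigma_\alpha-\sigma_*=-(\Gamma+o(1))\e^2\qquad\text{for all }|\alpha|<G .
\end{equation}
\end{proposition}

\begin{proof}
We claim that, uniformly for $m\in[c\mu^2,C\mu^2]^n$,
\begin{equation}\label{sig}
\sigma_{v(a)}(0,m)=\frac{2c_Qm_a+o(\mu^2)}{B_a^2},\qquad\sigma_v(0,m)=o\Big(\frac{\mu^2}{B^2}\Big)\ \text{ if $v$ is not tuned.}
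\end{equation}

The set $\{Y=0,\ z_{\kappa_a}=\sqrt{m_a}\,e^{\im\psi_a},\ z_j=0\text{ for }j\notin\cK\}$ is an invariant torus of $H_2+Z$, with angles $(\f,\psi)\in\T^{d+n}$. Its frequency map is $\varpi(\nu)=\nu\cdot\partial_{(Y,m)}H^0(0,m)=\omega(\nu)+O(L^C\mu^2/\gamma)$. Fix $j=j_v$, and let $b,U,V$ be the restrictions of $\mathfrak u$, $\partial_{z_j}\mathfrak u$, $\partial_{z_j}\bar{\mathfrak u}$ to this torus.

The map $\Theta$ sends orbits of $H_2+Z$ to solutions of \eqref{wick}, up to an error given by $D\Theta$ applied to the vector field of $\cR$. Differentiate this identity and its conjugate with respect to $z_j$. By \eqref{mass}, \eqref{restricted} and Cauchy estimates, $(b,U,V,\sigma_v(0,m))$ solves \eqref{floquet} up to $O(N^{-A})$. By \eqref{cauchy} this remains true after truncation to $|\ell|\le L$, $\sum|\nu_a|\le r$. By \eqref{cauchy}, \eqref{ulin} and Corollary \ref{cor:asy}, in the norm $\|\cdot\|$ we have
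\[
b=Q+\sum_a\sqrt{m_a}\,e^{\im\psi_a}+o(\mu),\qquad U=1+o(1),\qquad V=o(1).
\]
We apply Lemma \ref{lem:eik} with $\varrho=R^3$. For its parameter $B$ we take $B_a/2$ if $v=v(a)$, and $B$ otherwise. Its hypotheses follow from Lemma \ref{lem:Lambda} and, when $\pi(\nu)=0$, from (H2)(i).

The remainder in \eqref{shift} is within the errors allowed in \eqref{sig}. The term containing $|b|^4$, and all terms covered by Lemma \ref{lem:Lambda}(b), sum to $O(R^6\widehat B^{-2})=o(\mu^2B^{-2})$. This proves \eqref{sig} when $v$ is not tuned. If $v=v(a)$, by Lemma \ref{lem:Lambda}(a) the remaining terms give
\[
\frac{1+o(1)}{4B_a^2}\sum_{\pi(\nu)\parallel\bv_a}|W_\nu|^2 .
\]
Now $2|b|^2=2|Q|^2+4\,\mathrm{Re}\sum_i\sqrt{m_i}\,e^{\im\psi_i}\bar Q+o(\mu)$, and no short vector is parallel to $\bv_a$. By \eqref{notpar} the last sum is $8c_Qm_a+o(\mu^2)$. This proves \eqref{sig}.

If $s<1$, take $m_a^0=\mu^2$ for $a<n$ and $m_n^0=\Gamma\mu^2/(2c_Q)$. Then \eqref{tuned} follows from \eqref{cases} and \eqref{sig}.

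If $s>1$, put $m_a=\mu^2x_{v(a)}$ with $x_*=1$, and set $x_\alpha=0$ when $\alpha$ is not tuned. By \eqref{cases} and \eqref{sig}, the equations \eqref{tuned} with right hand side exactly $-\Gamma\e^2$ take the form
\[
x_{\alpha0}-x_\alpha-1=\mathcal E_\alpha(x),\qquad|\alpha|<G,
\]
where $\mathcal E$ is continuous and uniformly $o(1)$ on $[\frac12,G+1]^{n-1}$. The left hand side is an invertible triangular affine map. It vanishes when each $x_{\alpha0}$ is the number of final zeros of the word $\alpha0$, and this is an interior point. Brouwer's fixed point theorem gives a solution.
\end{proof}

\section{Nonlinear instability results}\label{sec:inst}

\paragraph{Proof of Theorem \ref{thm:crit}.}
Fix $\f_0\in\T^d$ and put $T=T_0\e^{-2}$. Let $\Omega^0_v=|j_v|^2+\sigma_v(0,m^0)$, and define
\[
\Omega'_*=\Omega_*^0-\Gamma\e^2,\qquad\Omega'_\alpha=\Omega^0_\alpha\ \ (|\alpha|=G),\qquad\Omega'_\alpha=\Omega'_{\alpha0}+\Omega'_{\alpha1}-\Omega'_*\ \ (|\alpha|<G).
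\]
Then $\Omega'$ is orthogonal to $\cL$. By \eqref{tuned}, $\Omega'_\alpha=\Omega^0_\alpha+o(\e^2)$ for every word $\alpha$.

Let $\zeta$ be the vector of external variables. Consider the orbit of $H\circ\Theta$ starting from
\[
\f=\f_0,\qquad Y=0,\qquad z_{\kappa_a}=\sqrt{m_a^0},\qquad z_{j_v}=\e a_v(0),\qquad\zeta=0,
\]
where $a(t)$ is given by Lemma \ref{lem:toy}. Write $z_{j_v}(t)=\e e^{-\im\Omega'_vt}\tilde a_v(\e^2t)$. We work on the largest interval $[0,T']\subset[0,T]$ on which
\begin{equation}\label{boot}
\|\zeta\|_{\ell^1}\le N^{-A},\qquad|Y|+|m-m^0|\le N^{-A},\qquad|\tilde a-a|\le1,
\end{equation}
and we improve each of these bounds.

\emph{The external variables.} By Proposition \ref{prop:res}(ii), $Z$ has no term linear in $\zeta$. The terms which are at least cubic in $\zeta$ contribute $O(\|\zeta\|_{\ell^1}^2)$ to the vector field. Hence, in $\ell^1$,
\begin{equation}\label{zeta}
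\im\dot\zeta=\Omega\zeta+\mathsf A(t)\zeta+\mathsf B(t)\bar\zeta+O(N^{-2A}),
\end{equation}
where $\mathsf A$ is Hermitian and $\mathsf B$ is symmetric. Their entries vanish unless $|p-p'|\le CN$. For $\mathsf A$ this is conservation of momentum. For $\mathsf B$ it holds because resonance implies $|p|^2+|p'|^2\le CN^2$. Moreover,
\begin{equation}\label{rows}
\sup_p\sum_{p'}|\mathsf A_{pp'}|\le1,\qquad\sup_p\sum_{p'}|\mathsf B_{pp'}|\le C\e^2 .
\end{equation}
The first bound follows from the estimates on $[Z_k]$, since $\mu L/\gamma\to0$. For the second, note that the monomials with at least three variables from $\Lambda$ contribute $O(\e^3L^2\gamma^{-2})=o(\e^2)$. By Proposition \ref{prop:res}(iii), the other monomials are $z_jz_{j'}\bar z_p\bar z_{p'}$, with $j,j'\in\Lambda$ and $p,p'\in\cP$, multiplied by powers of $Y$ and $m$. Those of degree $4$ have bounded coefficients by Lemma \ref{lem:quartic}, and the rest contribute $O(\e^2\mu^2L^3\gamma^{-3})=o(\e^2)$. Since $p,j,j'$ determine $p'$, \eqref{rows} follows.

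To pass from $\ell^2$ to $\ell^1$, fix a site $p_0$ and put $w_p=1+|p-p_0|^2/D^2$ with $D=N\e^{-2}$. If $|p-p'|\le CN$, then $w_p/w_{p'}=1+O(\e^2)$. As $\Omega+\mathsf A$ is self-adjoint, \eqref{rows} and Schur's test show that solutions of the homogeneous part of \eqref{zeta} satisfy
\[
\frac d{dt}\|w\zeta\|_{\ell^2}\le C\e^2\|w\zeta\|_{\ell^2}.
\]
Apply this to data supported at $p_0$, and use $\|\zeta\|_{\ell^1}\le CD\|w\zeta\|_{\ell^2}$. Since $p_0$ is arbitrary, the propagator has norm at most $CD$ on $\ell^1$ throughout $[0,T']$. Duhamel's formula gives
\[
\|\zeta(t)\|_{\ell^1}\le CDTN^{-2A}\le CN^{1+4s-2A}=o(N^{-A}).
\]

\emph{The actions.} The Hamiltonian \eqref{restricted} conserves $Y$ and $m$, and the other terms of $Z$ are at least quadratic in $\zeta$. So $|Y|+|m-m^0|\le CLTN^{-2A}=o(N^{-A})$.

\emph{The cascade.} By Lemmas \ref{lem:tree} and \ref{lem:quartic}, the part of $Z'$ of degree $4$ is the quartic part of \eqref{toy}, up to $o(1)$ in the coefficients. The remaining terms of $Z'$, the variation of $\sigma_v(Y,m)$, the terms containing $\zeta$, and $\cR$ contribute $o(\e^3)$ to $\dot z_{j_v}$. The rotation by $\Omega'$ leaves $Z'$ invariant. Hence, in the slow time,
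\[
\im\,\tilde a'=\partial_{\bar a}h_\Gamma(\tilde a)+o(1),
\]
and Gronwall's lemma gives $\tilde a=a+o(1)$. All the bounds \eqref{boot} have been improved, so $T'=T$.

\emph{Conclusion.} The image $u(t)$ of this orbit under $\Theta$ is a smooth solution of \eqref{wick}. Since $j_v/N\to\lambda_v^0$, Lemma \ref{lem:Hs} gives
\[
\|u(0)-q(\f_0)\|_{H^s}=|a(0)|_s+o(1)<\delta .
\]
By \eqref{boot} and Cauchy estimates, setting $Y$ and $\zeta$ equal to zero changes $u(t)$ by $O(\gamma^{-6}N^{-A})=o(\e)$ in $\cA$. So Lemma \ref{lem:Hs} gives $\|u(t)-q(\f(t))\|_\cA=o(1)$ on $[0,T]$. It also gives $|\hat u(T,j_\alpha)|=\e(|a_\alpha(T_0)|+o(1))$ for every word $\alpha$. Therefore
\[
\|u(T)\|_{H^s}\ge|a(T_0)|_s-o(1)>K .
\]
For $N$ large, $v=e^{-2\im Mt}u$ is the required solution of \eqref{NLS}.\qed

\section{Measure estimates}\label{sec:meas}

We recall what we use from \cite{PP}: Theorems 1 and 2 there, together with the estimates of the KAM theorem in its Part 3. We have normalized the equation as in \eqref{wick}. We have also undone the phase shifts of \cite[Theorem 2]{PP}, so that $z_j$ has charge $1$ and momentum $j$. In this section $o(1)$ refers to $\sa\to0$.

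\begin{theorem}[Procesi--Procesi]\label{thm:PP}
Let $S$ be generic. There is a nonempty open cone in $\R^d_+$ with the following property. If $\mathfrak K$ is a compact domain in this cone and $\sa$ is small, there are a Cantor set $\cO_\sa\subset\sa\mathfrak K$ of positive measure and invariant tori $\cT_\xi$, $\xi\in\cO_\sa$, such that:
\begin{itemize}
\item[(a)] Near $\cT_\xi$ there are equivariant symplectic coordinates, analytic for $\f$ in a strip and $z$ in a ball of an exponentially weighted $\ell^2$ space, in which $H$ has the form \eqref{H2P}. The $\sigma_j=\Omega_j-|j|^2$ are real and bounded, and the Melnikov conditions {\rm(H2)(ii)} hold.
\item[(b)] The normal quadratic part of the Birkhoff normal form splits into finite blocks. The coordinates in (a) are obtained from polar coordinates on $S$ and the diagonalization of these blocks, composed with maps which are $o(1)$-close to the identity.
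\item[(c)] Let $|j|^2+\sigma_j^0(\xi)$ be the frequencies of these blocks. The functions $\omega_i-|k^{(i)}|^2+\xi_i$ and $\sigma_j-\sigma^0_j$ have Lipschitz constant $o(1)$ in $\xi$, uniformly in $j$.
\end{itemize}
\end{theorem}

Outside a bounded set, the blocks join $p$ to $p+k^{(a)}-k^{(b)}$ when $p$ lies on the line
\[
\mathfrak l_{ab}=\{p:(p-k^{(b)})\cdot(k^{(a)}-k^{(b)})=0\}.
\]
By our assumption on $S$, a large $p$ lies on at most one such line. If it lies on none, then $\sigma_p^0=0$ and $\av{U_p}=1+o(1)$. If $p\in\mathfrak l_{ab}$, then (see also \cite{GXY}) $\sigma^0_p$ is an eigenvalue of
\begin{equation}\label{block}
\begin{pmatrix}0&2\sqrt{\xi_a\xi_b}\\2\sqrt{\xi_a\xi_b}&\xi_a-\xi_b\end{pmatrix},
\qquad\text{namely}\qquad
\sigma_p^0=\frac{\xi_a-\xi_b\pm D_{ab}}2,
\end{equation}
where $D_{ab}=(\xi_a^2+14\xi_a\xi_b+\xi_b^2)^{1/2}$. The Fourier coefficients of $U_p$ at $0$ and at $e_a-e_b$ are then, up to $o(1)$, the entries of the corresponding unit eigenvector. We label the eigenvalues in the same way along each line.

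\paragraph{Proof of Theorem \ref{thm:main}.}
We verify (H1) for all $\xi\in\cO_\sa$, and (H2) for almost all of them.

\emph{Reducibility.} Let $\cG(\f)$ be the differential of the coordinates in (a) along the torus. Both $\cG$ and its inverse, which is its symplectic adjoint, are bounded in the weighted space, uniformly on a strip. So each matrix entry of $\cG$ is bounded by $C$ times a ratio of two weights, and also by $C$ times the inverse ratio. Hence the entries are uniformly bounded on the strip. By equivariance, their Fourier coefficients are those of the functions $U_j,V_j$, which therefore decay exponentially, uniformly in $j$. It follows that $\cG$ and its inverse are bounded on $\ell^1$. The lower bound on $|\av{U_j}|$ follows from \eqref{block}. This proves (H1).

\emph{Limits along lines.} Fix $\xi$, $\ell\ne0$ and a primitive $w$, and let $p=\pi(\ell)+tw$. We claim that there is a number $\sigma(\ell,w)$ with
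\begin{equation}\label{toplitz}
|\sigma_p-\sigma(\ell,w)|\le C/|t|\qquad\text{for }|t|\ge C(|\ell|+|w|)^3 .
\end{equation}
This is a weak form of the line-T\"oplitz property of \cite{HLMP}, which has its origin in \cite{EK}. It follows directly from \eqref{floquet}, whose derivation used only (H1).

The Fourier coefficients of $U_p$ and $V_p$ with $|\nu|>|t|^{1/3}$ are exponentially small. The second equation in \eqref{floquet} thus gives $\|V_p\|\le C/|t|$. Let $\Pi$ be the projection on the harmonics with $\pi(\nu)\cdot w=0$. On the other harmonics with $|\nu|\le|t|^{1/3}$, the symbol in the first equation is at least $|t|$ in modulus. So $\|U_p-\Pi U_p\|\le C/|t|$, and
\[
\big\|\big(-\im\partial_t-2\im\,\pi(\ell)\cdot\nabla-\Delta+\Pi W-\sigma_p\big)\Pi U_p\big\|_{L^2}\le C/|t| .
\]
Apart from $\sigma_p$, this operator does not depend on $t$, and it is symmetric on the range of $\Pi$.

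Let $p_1=\pi(\ell)+t_1w$ with $|t_1|\ge|t|$. The points $p,p_1$ lie either on the same line $\mathfrak l_{ab}$ or on none. Since $\av{|U_p|^2}=1+\av{|V_p|^2}$, the description of the blocks gives $|\av{U_p\bar U_{p_1}}|\ge1/2$. Pairing the two approximate eigenvalue equations, we get $|\sigma_p-\sigma_{p_1}|\le C/|t|$. This proves \eqref{toplitz}.

\emph{The non-resonance conditions.} For $\eta(\ell)=1$ put
\[
f_{\ell,w}(\xi)=\omega\cdot\ell-|\pi(\ell)|^2-\sigma(\ell,w)-\sigma(\ell,w^\perp).
\]
No two of the lines $\mathfrak l_{ab}$ are orthogonal. So by (c), up to a function with Lipschitz constant $o(1)|\ell|$, the function $-f_{\ell,w}$ equals
\[
\xi\cdot\ell\qquad\text{or}\qquad\xi\cdot\ell+\tfrac12(\xi_a-\xi_b\pm D_{ab}).
\]
The gradient of $D_{ab}$ is bounded on $\R_+^d$. So there is $\ell_0$ such that, for $|\ell|\ge\ell_0$, the derivative of these functions in the direction of $\ell$ is at least $c|\ell|$. For $|\ell|<\ell_0$ we differentiate along $(1,\dots,1)$, and obtain $1$ or $1\pm4(\xi_a+\xi_b)/D_{ab}$. Since $D_{ab}\le2(\xi_a+\xi_b)$, this derivative has constant sign and modulus at least $1$.

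In both cases, for small $\sa$, Fubini's theorem gives
\[
\mathrm{meas}\{\xi\in\cO_\sa:|f_{\ell,w}(\xi)|\le X\}\le CX .
\]
Take $X=c\,(|\ell|+|w|)^{-d-3}$, sum over $(\ell,w)$, and let $c\to0$. For almost every $\xi$ there is thus $c>0$ with $|f_{\ell,w}(\xi)|\ge c\,(|\ell|+|w|)^{-d-3}$ for all $\ell,w$. Together with \eqref{toplitz}, this gives (H2)(iii).

The same argument, applied to $\omega\cdot\ell-k$ with $k\in\Z$, $|k|\le C|\ell|$, in the direction of $\ell$, gives (H2)(i) for almost every $\xi$. Condition (H2)(ii) is part of Theorem \ref{thm:PP}. Theorem \ref{thm:crit} now applies.\qed

\appendix
\section{Technical lemmas}

\begin{proof}[Proof of Lemma \ref{lem:eik}]
The symbol in the second equation of \eqref{floquet} is $-2|j|^2+O(\varrho|j|)$. Hence
\begin{equation}\label{Vexp}
V=-\frac{\bar b^2U}{2|j|^2}+O(\varrho|j|^{-3}).
\end{equation}
Let $\phi$ be the real solution of $-2j\cdot\nabla\phi=W$ with the same spectrum as $W$, so that $\|\phi\|\le C/B$. Put $U=e^{\im\phi}X$. Then $\|X-U\|\le C/B$ and $\|\nabla X\|\le C\varrho^{1/2}$. The first equation becomes
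\begin{gather*}
(\sigma+\im\partial_t+2\im j\cdot\nabla+\Delta)X=f,\\
f=(\partial_t\phi-\im\Delta\phi)X-2\im\nabla\phi\cdot\nabla X+|\nabla\phi|^2X+e^{-\im\phi}b^2V+O(B^{-4}),
\end{gather*}
and $\|f\|\le C\varrho/B$. Taking means, $\sigma\av X=\av f$, so $|\sigma|\le C\varrho/B$. The symbol on the left is $\sigma+\varpi(\nu)-2j\cdot\pi(\nu)-|\pi(\nu)|^2$. Therefore
\[
\sum_{\nu\in\cH,\ \pi(\nu)\ne0}|X_\nu|\le\frac{C\varrho}{B^2},\qquad\sum_{\nu\in\cH\setminus\{0\},\ \pi(\nu)=0}|X_\nu|\le\frac{C\varrho^2}{B}.
\]
This gives the bound on $U-\av U$.

We now compute $\av f$ more precisely. The function $\phi$ has only harmonics with $\pi(\nu)\neq0$. So the first two terms of $f$ have mean $O(\varrho^2B^{-3})$. By \eqref{Vexp}, the next two have mean
\[
\Big(\av{|\nabla\phi|^2}-\frac{\av{|b|^4}}{2|j|^2}\Big)\av X+O(\varrho^3B^{-3}).
\]
Dividing by $\av X$ and using Parseval's identity, we obtain \eqref{shift}.
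\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tree}]
For a fixed $g$, the equations in (a) and (b) are analytic in $(o_\alpha)$. They hold either identically or on a null set. There are countably many $g$, so we can choose the $o_\alpha$ near $\im$ and outside all these null sets. It remains to study the identities.

Modulo $\cL$, we may assume that $g$ is supported on the leaves and on $*$. Choosing $o_\alpha=\pm1$ suitably, we can make any given leaf equal to the root and all other leaves zero. In case (a) this gives $g=0$. In case (b) it gives $g_\alpha^2=g_\alpha$, so on the leaves $g$ is the indicator of a set $I$.

We show by induction on $G$ that $I$ is either empty or the set $I_\alpha$ of leaves below a vertex $\alpha$. This gives $g\in e_*+\cL$ or $g\in e_\alpha+\cL$. Taking $o_\emptyset=\pm1$ restricts the identity to either half of the tree. So the only case to consider is $I=I_\alpha\cup I_{\alpha'}$, with $\alpha$ and $\alpha'$ in different halves. The identity then says that $\lambda_\alpha\perp\lambda_{\alpha'}$ for all angles. If $|\alpha|>1$, varying the angle at the parent of $\alpha$ changes the direction of $\lambda_\alpha$ and fixes $\lambda_{\alpha'}$, which is impossible. The same applies to $\alpha'$. Hence $I=I_\emptyset$.

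For the last statement, let $I_*$ be the empty set. The map $e_v\mapsto\mathbf 1_{I_v}$ vanishes on $\cL$, so
\[
\mathbf 1_{I_{v_1}}+\mathbf 1_{I_{v_2}}=\mathbf 1_{I_{v_3}}+\mathbf 1_{I_{v_4}} .
\]
The sets $I_\alpha$ are dyadic intervals. If the sum takes the value $2$, the two intervals are nested and are recovered from its level sets. If it is the indicator of a set which is not a dyadic interval, they are the maximal dyadic intervals of that set, or both are empty. If it is $\mathbf 1_{I_\alpha}$, the only possible pairs are $\{\alpha,*\}$ and $\{\alpha0,\alpha1\}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:circ}]
We use the following fact. Let $f\in\Z[x]$ have degree $1$ or $2$, nonzero discriminant, and coefficients at most $N^C$. Then $f$ takes square values at $O(X^{1/2}\log N)$ integers of any interval of length $X\in[N^c,N^C]$. Indeed, only $O(\log N)$ primes divide the discriminant. For every other odd prime $\mathsf p$, $f$ is a quadratic non-residue on at least $(\mathsf p-3)/2$ classes. The large sieve \cite[Theorem 7.14]{IK}, applied with the primes up to $X^{1/2}$, gives the claim.

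Fix a short primitive $w$ and an integer $b$ with $|b|<\rho^{1/10}$, and suppose that a solution has $p\cdot w=b$. For $x\in\Z^2$ write $x_1=x\cdot w$ and $x_2=x\cdot w^\perp$. Let $P$ and $E$ be the right hand sides of the two equations in the statement. Then
\[
(p_2-p_2')^2=f(h_1,h_2):=2|w|^2E-P_2^2-2b^2-2(P_1-b)^2 .
\]
The pair $(h_1,h_2)$ determines $h$ and lies in a square of side $O(L^2\rho)$. We fix one of its coordinates and count the values of the other for which $f$ is a square. Put $t=\sum g_v$.

\emph{Case $t\notin\{0,1\}$.} The polynomial $f$ is quadratic in $h_1$, with leading coefficient $2t(1-t)<0$. Either its discriminant is nonzero, or $f\ge0$ for at most one value of $h_1$.

\emph{Case $t=0$.} Here $g=e_v-e_{v'}$, and $f=4|w|^2h\cdot(\lambda_v-\lambda_{v'})+\mathrm{const}$. It has degree one in $h_1$ or in $h_2$.

\emph{Case $t=1$.} Here $g=e_v$, and with $j=j_v$,
\[
f=(j_2-\pi_2)^2-4(\pi_1-b)j_1+2|w|^2e-2\pi_2^2-2b^2-2(\pi_1-b)^2 .
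\]
If $b\ne\pi_1$, this has degree one in $j_1$. If $b=\pi_1$, it equals $(j_2-\pi_2)^2+2|w|^2(e-|\pi|^2)$, whose discriminant in $j_2$ is nonzero unless $e=|\pi|^2$. Finally, if $b=\pi_1$ and $e=|\pi|^2$, then $p_1=\pi_1$ and $p_2\in\{\pi_2,j_2\}$. This is alternative (b).

Outside this last case, the probability that such a solution exists is at most $L^C\rho^{-1/2}$. There are at most $L^C\rho^{1/10}$ pairs $(w,b)$, and the lemma follows.
\end{proof}

\end{document}
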